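# Hyperbolic components of polynomials are aspherical

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milnor proved that every bounded hyperbolic component of degree $d$ polynomials is a cell. We determine the homotopy type of all the other components, in every degree. Each is a $K(\pi,1)$, and $\pi$ is the group of mapping classes of the dynamical plane that commute with the polynomial up to homotopy. In particular, the shift locus is aspherical in every degree and its monodromy is faithful.

## 1. Known results and the new theorem

Let $\mathcal H$ be the set of hyperbolic monic centered polynomials of degree $d\ge2$. Its connected components are the *hyperbolic components*. A component is bounded exactly when its Julia sets are connected.

**Previous work.**

* Milnor [M], generalizing work of Douady–Hubbard and McMullen, proved that bounded components are cells. He stresses that unbounded components are very different.
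* Branner and Hubbard [BH] described the cubic escape locus.
* The *shift locus* $\mathcal S_d$ is the component in which all critical points escape. Blanchard, Devaney and Keen [BDK] proved that $\pi_1(\mathcal S_d)$ surjects onto the automorphism group of the one-sided $d$-shift.
* Calegari [C1, C2] described $\mathcal S_d$ as a complex of spaces and proved that it is a $K(\pi,1)$ for $d=3,4$. He suggested that this holds for all $d$. Postel-Vinay [PV] has partial injectivity results for the related shuffle braid groups.
* Wang and Yin [WY] ask for the global topology of hyperbolic components in general, and answer the question for rational maps whose Julia sets are Cantor sets of circles.

To my knowledge, asphericity was open for $\mathcal S_d$ with $d\ge5$ and for general unbounded components.

**Markings.** For $p\in\mathcal H$, write $K_p$ for the filled Julia set, $J_p$ for the Julia set, $G_p$ for the Green function, and $X_p=\mathbb C\setminus K_p$. Let $\Pi_p=\pi_1(X_p)$, based in a half-plane $\{\operatorname{Re}z\gg0\}$. Since $p$ maps large positive numbers into this half-plane, it induces an endomorphism $p_*$ of the free group $\Pi_p$.

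A *marking* from $f$ to $p$ is an isomorphism $\varphi:\Pi_f\to\Pi_p$ such that

* $\varphi$ is induced by a compactly supported homeomorphism $k$ of $\mathbb C$ with $k(K_f)=K_p$, and
* $\varphi f_*=p_*\varphi$.

Let $C(f)$ be the group of markings from $f$ to itself. Let $\mathcal T(f)$ be the set of pairs $(p,\varphi)$, where $p\in\mathcal H$ and $\varphi$ is a marking from $f$ to $p$.

By [MSS, BR], the sets $K_p$ move locally by compactly supported isotopies of the plane. So the pairs $(\Pi_p,p_*)$ form a local system on $\mathcal H$, and $\mathcal T(f)$ is a covering space of a union of hyperbolic components.

**Theorem.** *Let $f\in\mathcal H$ have disconnected Julia set, and let $H$ be its hyperbolic component. Then $\mathcal T(f)$ is contractible. Consequently:*

1. *$H$ is aspherical.*
2. *Monodromy is an isomorphism $\pi_1(H,f)\cong C(f)$.*
3. *A polynomial $p\in\mathcal H$ lies in $H$ if and only if there is a marking from $f$ to $p$.*

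**Corollary.** *In every degree, every hyperbolic component is a $K(\pi,1)$ with torsion-free fundamental group. For an unbounded component, the monodromy $\pi_1(H,f)\to\operatorname{Out}(\Pi_f)$ is injective. In particular, $\pi_1(\mathcal S_d)$ embeds in the mapping class group of the plane minus a Cantor set.*

**Method.** Sections 3 and 4 show that a space of topological models for $f$ is contractible. Section 3 is a parametrized, constrained, planar version of Edmonds' deformation of maps to branched coverings [Ed]. Section 4 uses a lattice contraction of a kind familiar from Garside theory (compare [Be]). Sections 5 and 6 pass between models and polynomials. The surgery in Lemma 4 adapts Milnor's Blaschke product models.

## 2. Conventions

A *family* is a continuous family parametrized by a compact polyhedron. For families, "near a set" means on a neighborhood independent of the parameter. A collection of objects is *weakly contractible* if every family over $S^n$ extends over $B^{n+1}$, for all $n\ge-1$. The case $n=-1$ says that the collection is nonempty.

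We use the following classical facts about compact oriented surfaces whose components have nonempty boundary [Pa, Sm, Ep, ES, Gr].

* **(S1)** Isotopy extension holds with parameters. In particular, forgetting some members of a system of disjoint arcs or curves is a fibration.
* **(S2)** The diffeomorphisms that agree with a given one near the boundary, and are homotopic to it rel boundary, form a weakly contractible space.
* **(S3)** So do the properly embedded arcs that agree with a given one near its ends and are homotopic to it rel ends. So do the unparametrized simple closed curves homotopic to a given non-contractible one.

We write $E\Subset N$ for $E\subset\operatorname{int}N$. A *multidisc* is a finite disjoint union of smooth closed discs in $\mathbb C$. A multidisc $N$ is *around* $E$ if $E\Subset N$ and every component of $N$ meets $E$.

For compact $E$, let $\widehat E$ be the union of $E$ and its bounded complementary components. If $g:\mathbb C\to\mathbb C$ is proper and $N$ is a multidisc, then
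$$g^{-1}(E)\Subset N\ \Longrightarrow\ g^{-1}(\widehat E)\Subset N, \tag{1}$$
because $g(\mathbb C\setminus\operatorname{int}N)$ is connected, unbounded, and misses $E$.

Fix $f$ as in the Theorem, and write $K=K_f$. A level $\varepsilon>0$ is *low* if it is a regular value of $G_f$ and is less than $G_f(c)$ for every escaping critical point $c$. Choose a low $\varepsilon$, and choose $R$ with $R/d$ above all critical levels. Put
$$V=\{G_f\le\varepsilon\},\quad U=f^{-1}(V),\quad D=\{G_f\le R\},\quad D'=f^{-1}(D).$$
Then $U\Subset V\Subset D'\Subset D$ are multidiscs around $K$, and $V$ is disconnected. Put
$$\Sigma=D'\setminus\operatorname{int}U,\qquad \Omega=D\setminus\operatorname{int}V,\qquad A=D'\setminus\operatorname{int}V.$$
For a multidisc $N$ around $K$, the group $\pi(N)=\pi_1(\mathbb C\setminus\operatorname{int}N)$ is a subgroup of $\Pi_f$.

Let $\mathcal B$ be the set of $C^1$ quasiregular maps $g:\mathbb C\to\mathbb C$ such that

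* $g$ is a smooth local diffeomorphism away from its branch points;
* $g=f$ near $\mathbb C\setminus\operatorname{int}\Sigma$;
* $g:\Sigma\to\Omega$ is homotopic to $f$ rel $\partial\Sigma$.

Counting preimages gives $g^{-1}(V)=U$ and $g^{-1}(D)=D'$. Families in $\mathcal B$ are required to be $C^1$-continuous, to be $C^\infty$-continuous away from the branch points, and to have uniformly bounded dilatation.

## 3. Branched coverings with prescribed inclusions

**Proposition 1.** *Let $M_1\subset\dots\subset M_q\Subset D'$ be multidiscs around $U$, and let $N_1\subset\dots\subset N_q\Subset D$ be multidiscs around $V$. Assume that each inclusion is either an equality or $\Subset$, and that $f_*\pi(M_i)\subset\pi(N_i)$ for all $i$. Then*
$$\mathcal E=\{g\in\mathcal B:\ g^{-1}(N_i)\Subset M_i\text{ for all }i\}$$
*is weakly contractible.*

*Proof.* Let $g_s$, $s\in S^n$, be a family in $\mathcal E$.

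**Step 1: extension through arbitrary maps.** Let $\Sigma_0$ be $\Sigma$ minus a thin boundary collar on which every $g_s$ equals $f$. Put $\Omega_0=\operatorname{int}\Omega$. For $i\ge1$, put $\Sigma_i=\Sigma_0\setminus\operatorname{int}M_i$ and $\Omega_i=\Omega_0\setminus N_i$.

Take base points near the outer boundaries. In the universal covers, let $\widetilde\Sigma_i$ and $\widetilde\Omega_i$ be the based components over these subsurfaces. Each $\widetilde\Omega_i$ is contractible. The based lifts $\tilde g_s$ are $f_*$-equivariant, agree with $\tilde f$ over $\partial\Sigma_0$, and send $\widetilde\Sigma_i$ into $\widetilde\Omega_i$.

Triangulate $\Sigma_0$ so that the $\Sigma_i$ are subcomplexes. Extend the family over $B^{n+1}$ cell by cell, keeping it equal to $\tilde f$ over the boundary. Given a cell, take the largest $i$ for which it lies in $\Sigma_i$. Lift it to $\widetilde\Sigma_i$, extend the family there with values in $\widetilde\Omega_i$, and translate equivariantly. The hypothesis on fundamental groups ensures that at each stage $\widetilde\Sigma_i$ still maps into $\widetilde\Omega_i$.

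Make the family radially constant near $S^n$. Then mollify it in $z$, away from $\partial\Sigma$, with a small radius that tends to zero at $S^n$. We obtain a $C^1$-continuous family $\gamma_s:\Sigma\to\Omega$, $s\in B^{n+1}$, which extends $g_s$ and is smooth for interior $s$. Each $\gamma_s$ equals $f$ near $\partial\Sigma$, is homotopic to $f$ rel $\partial\Sigma$, maps interior to interior, and satisfies $\gamma_s^{-1}(N_i)\Subset M_i$.

**Step 2: patterns of arcs.** Choose smooth coordinates on the target in which $D$ and all components of $V$ and of the $N_i$ are round discs centered on the real axis. Number the components of $V$ from left to right as $V_1,\dots,V_l$.

For $|t|$ small, let $F^t\subset\Omega$ consist of the horizontal segments at height $t$ from $V_j$ to $V_{j+1}$, together with the one from $V_l$ to $\partial D$. Let $F_i^t$ consist of the segments that join two discs in the same component of $N_i$. Then $N_i$ is a regular neighborhood of $V\cup F_i^t$.

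Suppose that $\gamma$ is one of the $\gamma_s$, or belongs to $\mathcal B$, and is transverse to $F^t$. The preimage of a segment is an oriented $1$-manifold. Its boundary consists of $d$ initial points over the left end and $d$ terminal points over the right end. So it consists of $d$ arcs running from the former to the latter, and possibly some circles, which we ignore. For $\gamma\in\mathcal B$ there are no circles.

Say that $\gamma$ *has the pattern* $(t,a)$ if

* $\gamma$ is transverse to $F^t$;
* $a$ is the list of homotopy classes, rel ends, of these arcs;
* for every $i$, the arcs over $F_i^t$ lie in $\operatorname{int}M_i$.

For a finite nonempty set $I$ of patterns, let $\mathcal B(I)$ consist of the $g\in\mathcal B$ that have every pattern in $I$.

*Claim. If some $\gamma_s$ has every pattern in $I$, then $\mathcal B(I)$ is weakly contractible.*

Let $F$ be the union of the $F^t$ occurring in $I$. From any boundary circle over $\partial V_j$, an arc of $\gamma_s$ leads to a circle over $\partial V_{j+1}$, and so on until $\partial D'$ is reached. Hence the arcs and $\partial\Sigma$ form a connected graph, whose complementary regions in $\Sigma$ are discs.

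Near this graph, define $g_0$ to be an orientation-preserving local diffeomorphism that equals $f$ near $\partial\Sigma$ and maps each arc diffeomorphically onto its segment. The boundary circuit of each complementary disc then covers the boundary circuit of a disc of $\Omega\setminus F$, with some degree $m\ge1$. Extend $g_0$ over that disc as $z^m$ in suitable coordinates. On the graph, $g_0$ is homotopic to $\gamma_s$ rel $\partial\Sigma$. Since $\Omega$ is aspherical, the homotopy extends over $\Sigma$. Thus $g_0\in\mathcal B(I)$.

Next, consider the systems of disjoint arcs that have the prescribed ends and homotopy classes and lie in the prescribed $M_i$. Choose the arcs one at a time: first those required to lie in $M_1$, then those required to lie in $M_2$, and so on. Each arc is chosen in $M_i\setminus\operatorname{int}U$, or in $\Sigma$, cut along the earlier arcs. That surface is $\pi_1$-injective in $\Sigma$, so the homotopy class of the arc in it is determined. By (S1) and (S3), the space of systems is weakly contractible.

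Now take a family in $\mathcal B(I)$ over a sphere. Precomposing with isotopies, we can make all its members agree with $g_0$ on the arcs. By uniqueness of tubular neighborhoods, we can make them agree with $g_0$ near the arcs.

It remains to contract finitely many families of branched coverings $g$ of the unit disc that equal $z^m$ near the boundary. For $m=1$, use (S2). For $m\ge2$, use the Alexander trick: replace $g$ by $u^mg(z/u)$ on $|z|\le u$ and by $z^m$ elsewhere, and let $u\to0$. This preserves the dilatation bound, and it is $C^1$-continuous at $u=0$ because $m\ge2$. The claim follows.

**Step 3: extension through branched coverings.** Every $\gamma_s$ has some pattern. For interior $s$ this is Sard's theorem, and for $s\in S^n$ it suffices to avoid the branch values. Having a given pattern is an open condition on $s$.

Choose finitely many patterns whose open sets cover $B^{n+1}$, and triangulate the ball so that every simplex lies in one of these sets. For a simplex $\tau$, let $I(\tau)$ be the set of chosen patterns that hold throughout $\tau$. If $\tau'$ is a face of $\tau$, then $I(\tau')\supset I(\tau)$. By the claim and induction on skeleta, $g_s$ extends over the ball, with $g_s\in\mathcal B(I(\tau))$ for $s\in\tau$.

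**Step 4: restoring the inclusions.** For each $s$, consider the set of small $t$ such that $g_s^{-1}(V\cup F_i^t)\Subset M_i$ for all $i$. It is nonempty by Step 3, and it is an interval by (1). The condition is open in $(s,t)$, and it holds at $t=0$ when $s\in S^n$. A partition of unity gives a continuous choice $t(s)$ that vanishes on $S^n$.

Choose a neighborhood $V^+$ of $V$ with $g_s^{-1}(V^+)\Subset M_1$ for all $s$. Choose an isotopy $\sigma_t$, supported in $\operatorname{int}\Omega$, with $\sigma_0=\mathrm{id}$ and $\sigma_t(F_i^0)\subset F_i^t\cup V^+$. Replace $g_s$ by $\sigma_{t(s)}^{-1}g_s$. By compactness, there are now neighborhoods $O_1\subset\dots\subset O_q$ of the sets $V\cup F_i^0$ such that $g_s^{-1}(O_i)\Subset M_i$ for all $s$.

Finally, there is an isotopy $\theta_u$, supported in $\operatorname{int}\Omega$, with
$$\theta_0=\mathrm{id},\qquad \theta_u(N_i)\subset N_i,\qquad \theta_1(N_i)\subset O_i.$$
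To construct it, shrink $N_1$ toward its spine, then shrink $N_2$ while fixing the shrunken $N_1$, and continue. The family $\theta_1^{-1}g_s$ lies in $\mathcal E$ over the whole ball. Over $S^n$ it is joined to the original family by $\theta_u^{-1}g_s\in\mathcal E$. ∎

## 4. Escaping branched coverings

Call a subgroup of $\Pi_f$ *outer* if it equals $\pi(N)$ for some multidisc $N\Subset D'$ around $V$. The largest outer subgroup is $\pi(V)$. The smallest is the cyclic group $\pi(D')$.

**Lemma 2.** *(a) The intersection of two outer subgroups is outer.*

*(b) Given outer subgroups $x_1\supset\dots\supset x_q$, the chains $N_1\Subset\dots\Subset N_q\Subset D'$ of multidiscs around $V$ with $\pi(N_i)=x_i$ form a weakly contractible space.*

*Proof.* Give $A$ a hyperbolic metric with geodesic boundary. Let $S(N)$ be the subsurface with geodesic boundary that represents $A\setminus\operatorname{int}N$. If $N$ is connected, take $S(N)=\partial D'$. The based lift of $S(N)$ is the convex hull of the limit set of $\pi(N)$, and its stabilizer is $\pi(N)$. So $\pi(N)$ determines $N$ up to isotopy, and inclusions of outer groups correspond to inclusions of these subsurfaces.

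(a) We may assume that neither group is $\pi(D')$. Let $S$ be the component of $S(N)\cap S(N')$ containing $\partial D'$. It is a subsurface with corners. Its based lift is the intersection of the two convex hulls, so it is simply connected, with stabilizer $\pi(N)\cap\pi(N')$. Thus $S$ is $\pi_1$-injective and carries this group. By injectivity, each bounded complementary disc of $S$ meets $V$. Enlarging these discs slightly and smoothing them gives the required multidisc.

(b) A chain exists: push the geodesic boundaries outward by small amounts increasing with $i$, and use curves parallel to $\partial D'$ for terms equal to $\pi(D')$. Once $N_i$ is chosen, the first paragraph, applied to $A\setminus\operatorname{int}N_i$, shows that $x_{i+1}$ determines the isotopy class of $\partial N_{i+1}$ there. (If that surface is an annulus, this is immediate.) Now apply (S1) and (S3). ∎

Let $\mathcal Z\subset\mathcal B$ consist of the maps for which every orbit outside $K$ tends to infinity. It contains $f$.

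**Proposition 3.** *$\mathcal Z$ is weakly contractible.*

*Proof.* Suppose that $g\in\mathcal B$ admits multidiscs $V=N_0\Subset N_1\Subset\dots\Subset N_{r+1}=D'$ with
$$g^{-1}(N_{i+1})\Subset N_i\qquad(0\le i\le r). \tag{2}$$
Then $g\in\mathcal Z$. Indeed, an orbit outside $K$ first leaves $V$, and $r+1$ steps later it is outside $D'$.

Let $g_s$, $s\in S^n$, be a family in $\mathcal Z$.

**Step 1: local chains satisfying (2).** Choose a continuous $\chi:\mathbb C\to[0,1]$, supported in $\operatorname{int}D'$ and equal to $1$ on every $g_s^{-1}(D')$. On $\mathbb C\setminus\operatorname{int}V$, put $e_s=\sum_{j\ge0}\chi\circ g_s^j$. By compactness, the number of nonzero terms is uniformly bounded.

Choose an integer $r>2\max e_s$. Choose a continuous $\kappa:\mathbb C\to[0,1]$ that vanishes near $V$, and equals $1$ near $\mathbb C\setminus\operatorname{int}D'$ and on every $g_s(A)$. If $z\in A$ and $g_s(z)\in D'$, then the function $\kappa\,(r-2e_s)$ increases by at least $2$ from $z$ to $g_s(z)$.

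Mollifying gives a family of smooth functions $u_s:\mathbb C\to[0,r]$, equal to $0$ near $V$ and to $r$ near $\mathbb C\setminus\operatorname{int}D'$, such that
$$u_s(g_s(z))>u_s(z)+1\qquad\text{if } z\in A,\ g_s(z)\in D'. \tag{3}$$

For a regular value $\ell\in(0,r)$, let $E_s(\ell)$ be the union of the components of $\{u_s\le\ell\}$ that meet $V$. Put $N_s(\ell)=\widehat{E_s(\ell)}$. These are multidiscs around $V$, strictly nested as $\ell$ increases.

Since $g_s$ is open and proper, each component of $g_s^{-1}(E_s(\ell+1))$ maps onto a component of $E_s(\ell+1)$, and therefore meets $U$. By (3), it lies in $\operatorname{int}E_s(\ell)$. By (1),
$$g_s^{-1}(N_s(\ell+1))\Subset N_s(\ell).$$
In the same way, $g_s^{-1}(N_s(\ell))\Subset V$ for $\ell<1$, and $g_s^{-1}(D')\Subset N_s(\ell)$ for $\ell>r-1$.

Triangulate $S^n$ finely. Assign distinct numbers $t_v\in(0,1)$ to the vertices, so that $t_v,\dots,t_v+r-1$ are regular values of $u_s$ for all $s$ in the closed star of $v$. Order the vertices by $t_v$. On the star of $v$, the multidiscs
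$$N_i^v(s)=N_s(t_v+i-1),\qquad 1\le i\le r,$$
move by isotopy and satisfy (2).

**Step 2: contracting the associated groups.** A *flag* is a decreasing sequence $x=(x_i)_{i\in\mathbb Z}$ of outer subgroups with
$$x_i=\pi(V)\ \ (i\le0),\qquad x_i=\pi(D')\ \ (i>r),\qquad f_*x_i\subset x_{i+1}.$$
A list of flags $x^0,\dots,x^k$ is *interleaved* if
$$x_i^0\supset x_i^1\supset\dots\supset x_i^k\supset x_{i+1}^0\quad\text{for all }i.$$
Since $g_{s*}=f_*$, the groups $x_i^v=\pi(N_i^v(s))$ define a flag $x^v$. The flags at the ordered vertices of any simplex are interleaved.

Let $y_i=\bigcap_vx_i^v$. By Lemma 2(a), $y$ is a flag, and so is
$$x_i^{v,j}=x_i^v\cap y_{i-r+j}\qquad(0\le j\le r).$$
We have $x^{v,0}=x^v$ and $x^{v,r}=y$.

Give $S^n\times[0,r]$ the standard prism triangulation. Over a simplex $v_0<\dots<v_k$, its ordered simplices are
$$(v_0,j),\dots,(v_a,j),(v_a,j+1),\dots,(v_k,j+1).$$
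Label the vertex $(v,j)$ by $x^{v,j}$. The labels on such a simplex are interleaved. They decrease along the list, and
$$x_i^{v_k,j+1}=x_i^{v_k}\cap y_{i-r+j+1}\ \supset\ x_{i+1}^{v_0}\cap y_{i+1-r+j}=x_{i+1}^{v_0,j}.$$
Cone off $S^n\times\{r\}$ with a last vertex labeled $y$. We now have a triangulated ball bounded by $S^n$, with a flag $x^w$ at each vertex $w$, and the flags on each simplex are interleaved.

**Step 3: realization.** For a simplex $\tau$ of the barycentric subdivision, let $I(\tau)$ be the vertex set of the smallest original simplex whose barycenter is a vertex of $\tau$. If $\tau'$ is a face of $\tau$, then $I(\tau')\supset I(\tau)$.

By induction on skeleta, we construct for $s\in\tau$:

* multidiscs $N_i^w(s)$, for $w\in I(\tau)$ and $1\le i\le r$, which realize $x_i^w$ and are strictly nested in the lexicographic order of $(i,w)$;
* maps $g_s\in\mathcal B$ that satisfy (2) for each $w\in I(\tau)$.

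Step 1 provides these on $S^n$. Suppose they are given on $\partial\tau$. The multidiscs extend over $\tau$ by Lemma 2(b). By (S1), after conjugating by a family of diffeomorphisms supported in $\operatorname{int}A$ and isotopic to the identity there, we may assume that they are constant on $\tau$. Proposition 1, applied to the pairs $(N_i^w,N_{i+1}^w)$ with $0\le i\le r$, now extends $g_s$ over $\tau$.

Every resulting map satisfies (2), so it lies in $\mathcal Z$. ∎

## 5. Central polynomials and straightening

Call $p\in\mathcal H$ *central* if its bounded Fatou components $W$ contain points $o_W$ such that $W\cap p^{-1}(o_{p(W)})=\{o_W\}$. In Riemann coordinates centered at these points, $p:W\to p(W)$ then has the form $\lambda z^m$. In particular, all bounded critical orbits are finite. Every polynomial in the shift locus is central.

We use standard facts about hyperbolic polynomials. The Julia set has area zero, and the bounded Fatou components are Jordan domains whose diameters tend to zero.

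**Lemma 4.** *Every family in $\mathcal H$ is homotopic in $\mathcal H$ to a family of central polynomials.*

*Proof.* For a periodic component $W$ of $p$, let $o_W$ be its attracting periodic point. For the other components, define $o_W$ inductively as the hyperbolic center of mass of $W\cap p^{-1}(o_{p(W)})$, counted with multiplicity. In Riemann coordinates centered at these points, $p|_W$ is the member $\beta_1$ of the family
$$\beta_\tau(z)=\lambda\prod_{j=1}^m\frac{z-\tau a_j}{1-\tau\bar a_jz},\qquad 0\le\tau\le1.$$
This family is compatible with rotations of the coordinates. It is constant if $m=1$, and $\beta_\tau(0)=0$ if $W$ is periodic.

Put $x=\log|z|$, and take $r_0$ close to $1$. Choose a smooth $\chi(x)\in[0,1]$ that equals $1$ for $x\le\log r_0$, vanishes near $x=0$, and has $|x\chi'(x)|$ uniformly small. This is possible because $\int dx/|x|$ diverges. For $0\le t\le1$, replace $p$ in each $W$ by
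$$T_t(z)=\beta_{1-t\chi(x)}(z).$$

Let $L_\tau(w)=\log\beta_\tau(e^w)$. On the line $x=\operatorname{Re}w=0$, the derivative $L_\tau'$ is positive and $\partial_\tau L_\tau$ is imaginary. So in logarithmic coordinates, the Jacobian of $T_t$ on $r_0\le|z|<1$ is
$$|L_\tau'|^2-t\chi'(x)\operatorname{Re}\big(\overline{\partial_\tau L_\tau}\,L_\tau'\big)=|L_\tau'|^2+O(|x\chi'(x)|)>0.$$
Thus $T_t$ is quasiregular, and holomorphic outside finitely many compact annuli. By compactness, one choice of $r_0$ and $\chi$ works for the whole family.

In periodic components, the Schwarz lemma gives $|T_t(z)|\le|z|$, with a definite contraction on those annuli. Hence each orbit meets the annuli a bounded number of times, and orbits in $\operatorname{int}K_p$ still converge to attracting cycles.

Take the invariant conformal structure that is standard outside $\operatorname{int}K_p$ and on the discs $|z|<r_0$ in periodic components. Its dilatation is uniformly bounded. Its Beltrami coefficient depends continuously on $(p,t)$, in the sense of almost everywhere convergence. Straighten it by the quasiconformal map of the form $z+O(1/z)$ at infinity. By [AB], this gives a homotopy in $\mathcal H$ starting at the given family. At $t=1$, the only zero of $T_1$ in each coordinate disc is $0$. So the final polynomials are central. ∎

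**Lemma 5.** *Let $p,p'$ be central. Let $\Phi$ be a homeomorphism of $\mathbb C$ that restricts to a conformal conjugacy $X_p\to X_{p'}$, with $\Phi(z)=z+O(1/z)$. Then $p=p'$, and $\Phi$ is the identity on $X_p$.*

*Proof.* By continuity, $\Phi$ is a conjugacy on $J_p$. On the boundary of a periodic Fatou component, it conjugates two circle maps of the form $\lambda z^m$ with $m\ge2$. So it is a rotation in the centered Riemann coordinates. By lifting, the same holds for every bounded component. Redefine $\Phi$ in each component to be that rotation. The result is a global topological conjugacy, conformal off $J_p$.

Every small disc centered on $J_p$ is mapped by some iterate to a definite size, univalently and with bounded distortion. The corresponding iterate of $p'$ also has bounded distortion. With the uniform continuity of $\Phi^{\pm1}$, this bounds the circular dilatation of $\Phi$ at every point of $J_p$. So $\Phi$ is quasiconformal. It is conformal almost everywhere, hence affine, hence the identity. ∎

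From now on, assume that $f$ is central.

**Straightening.** For $g\in\mathcal Z$, take the $g$-invariant conformal structure that is standard on $K$ and outside $D'$. Each orbit meets $\Sigma$ a bounded number of times, uniformly in families, so the dilatation is bounded. Let $q_g(z)=z+O(1/z)$ straighten this structure.

Then $P_g=q_g\,g\,q_g^{-1}$ is a central polynomial in $\mathcal H$. The map $q_g$ can be made compactly supported by an isotopy near infinity, and $g_*=f_*$. So $q_{g*}$ is a marking. In a family, the Beltrami coefficients converge almost everywhere, by $C^1$-continuity. Therefore
$$\operatorname{St}(g)=(P_g,\,q_{g*})$$
takes families in $\mathcal Z$ to families in $\mathcal T(f)$.

## 6. Every central family is a straightening

**Proposition 6.** *Let $(p_s,\varphi_s)$ be a family in $\mathcal T(f)$ with every $p_s$ central. For suitable $\varepsilon$ and $R$, there is a family $g_s\in\mathcal Z$ with $\operatorname{St}(g_s)=(p_s,\varphi_s)$.*

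Write $X_s,K_s,G_s$ for the objects attached to $p_s$. The main difficulty is to choose, continuously in $s$, a copy of $V$ that contains its own preimage. We use geodesics of an invariant metric.

A *figure eight* means the figure-eight curve of a $\pi_1$-injective embedded pair of pants. Any two curves freely homotopic to the same figure eight intersect, because they have lifts with linked endpoints.

**Lemma 7.** *Let $p$ be central with disconnected Julia set, and let $\eta$ be a low level for $p$. Put $Y=\{0<G_p\le\eta\}$. There is a collection of loops of bounded length, lying in a compact subset of $Y$, with the following property. Every $z\in Y$ lies on a closed lift $\ell_z$ of one of these loops under an iterate of $p$, and $\ell_z$ is homotopic to a figure eight. Moreover, $\operatorname{diam}\ell_z\to0$ as $z\to K_p$.*

*Proof.* Every nonempty relatively open and closed subset of $K_p$ has an iterated image containing $J_p$. So no such subset is connected. Consequently, every component of a sublevel set of $G_p$ contains infinitely many components of $K_p$.

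The postcritical set meets $\{G_p\le\eta\}$ in a finite set. Hence each component of $\{G_p\le\eta\}$ contains a disc that misses the postcritical set and contains a figure eight of $X_p$. All iterated lifts of this figure eight are figure eights.

Join each point of the compact band $\{\eta/d\le G_p\le\eta\}$ to the figure eight in its component, by a path of bounded length in a fixed compact subset of $Y$. This gives the loops. Every $z\in Y$ has an iterate in the band, and $p:p^{-1}(Y)\to Y$ is a covering. This gives $\ell_z$.

By the Schwarz lemma, applied on a slightly larger sublevel set, the lifts have bounded hyperbolic length in $X_p$. They approach $K_p$ as $z$ does, so their diameters tend to zero. ∎

**Lemma 8.** *There exist $\eta>0$, below all escaping critical levels of all the $p_s$, and a family of complete, smooth, negatively curved conformal metrics $\rho_s$ on $X_s$, such that $p_s^*\rho_s=\rho_s$ on $\{0<G_s<\eta/d\}$.*

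*Proof.* The density $\omega_s=|\nabla G_s|/G_s$ is invariant. Away from its zeros it satisfies $\Delta\log\omega_s=\omega_s^2>0$, which is the condition for negative curvature. Any metric dominating $\omega_s$ is complete, because $\log G_s$ is proper on $X_s$. We also use the inequality
$$\Delta\log(a+b)\ \ge\ \frac{a\,\Delta\log a+b\,\Delta\log b}{a+b}. \tag{4}$$

Fix $s_0$ and a low level $\eta$ for $p_{s_0}$. The density $\omega_{s_0}$ has finitely many zeros in $\{G_{s_0}\ge\eta/d\}$. Let $\chi\ge0$ be a bump function equal to $1$ near them, whose support avoids the levels $\eta$ and $\eta/d$. For $s$ near $s_0$, put
$$\rho_s^2=\omega_s^2+\delta\chi e^{|z|^2}\quad\text{on }\{G_s\ge\eta/d\}.$$
Extend $\rho_s$ to lower levels by pulling back from the band $\{\eta/d\le G_s\le\eta\}$. The curvature is negative near the zeros by (4), and elsewhere if $\delta$ is small.

Combine finitely many such families $\rho_s^2$ by a partition of unity in $s$, and take the least $\eta$. By (4), the curvature remains negative. ∎

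**Lemma 9.** *For a suitable low $\varepsilon$, there is a family of multidiscs $V_s\subset\{G_s<\eta\}$ around $K_s$ such that $U_s=p_s^{-1}(V_s)\Subset V_s$. For each $s$, the marking $\varphi_s$ is induced by a compactly supported homeomorphism $k$ taking $(K,U,V)$ to $(K_s,U_s,V_s)$.*

*Proof.* Fix a low level $\varepsilon_0$ for $f$, and put $V^m=\{G_f\le\varepsilon_0d^{-m}\}$. For a component $c$ of $\partial V^m$, let $c_s$ be the closed $\rho_s$-geodesic in the class $\varphi_s(c)$. It exists because $c$ essentially crosses some other closed curve, which keeps a minimizing sequence in a compact set. By negative curvature, $c_s$ is unique, simple, and continuous in $s$. Disjoint nonhomotopic curves have disjoint geodesics.

Let $S_s^m$ be the open region outside the curves $c_s$, for $c\subset\partial V^m$. These regions increase with $m$. We claim that their union $S_s$ is $X_s$.

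Their fundamental groups exhaust $\pi_1(X_s)$. So the preimage of $S_s$ in the universal cover is connected, and it is an increasing union of convex sets.

Apply Lemma 7 to $p_s$, with a low level below $\eta$. By invariance, the curves $\ell_z$ have bounded $\rho_s$-length. Each is homotopic into $S_s$, so it meets $S_s$ by the intersection property of figure eights. Also, $S_s$ contains a neighborhood of infinity. Thus all of $X_s$ lies within a bounded distance of $S_s$.

A proper open convex subset of a complete, simply connected, negatively curved surface omits a half-plane. A half-plane contains points arbitrarily far from its boundary. This proves the claim.

By compactness in $s$ and monotonicity in $m$, some $m$ satisfies $S_s^m\supset\{G_s\ge\eta/d\}$ for all $s$. Take $V=V^m$, so that $U=V^{m+1}$.

For a component $c'$ of $\partial U$, the curve $p_s(c'_s)$ is a geodesic. Since $p_{s*}\varphi_s=\varphi_sf_*$, it covers $(f(c'))_s$. The discs bounded by the $c'_s$ cover $K_s$. Therefore they make up the entire preimage of the multidisc bounded by the $c_s$, $c\subset\partial V$.

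It remains to separate geodesics that coincide. For $c\subset\partial V$, let $n(c)\ge1$ be the least $n$ such that $f^n$ maps the part of $J_f$ inside $c$ onto $J_f$. If $c'\subset\partial U$ is homotopic to $c\subset\partial V$, then $n(f(c'))=n(c)-1$.

Let $V_s$ be bounded by the curves at distance $\delta\,n(c)$ outside the $c_s$. Then $U_s$ is bounded by the curves at distance $\delta\,n(f(c'))$ outside the $c'_s$. For small $\delta>0$, we get $U_s\Subset V_s$ for all $s$.

The curves of $\partial U_s\cup\partial V_s$ are disjoint and lie in the homotopy classes prescribed by $\varphi_s$, and parallel curves occur in the correct order. An isotopy in $X_s$ therefore adjusts any representative of $\varphi_s$ to the required $k$. ∎

*Proof of Proposition 6.* Take $V$ and $V_s$ from Lemma 9. Take $R/d$ above all critical levels of $f$ and of the $p_s$. Let $\tilde f$ and $\tilde p_s$ be the based lifts to the universal covers of $X_f$ and $X_s$.

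**Construction of $g_s$.** We construct a family of diffeomorphisms
$$h_s:\mathbb C\setminus\operatorname{int}U\to\mathbb C\setminus\operatorname{int}U_s,$$
together with $\varphi_s$-equivariant lifts $\tilde h_s$, in four stages.

1. Near $\mathbb C\setminus\operatorname{int}D'$, use the Böttcher conjugacy $z+O(1/z)$ from $f$ to $p_s$, and extend its based lift equivariantly.

2. The lines over $\partial V$ are determined by their stabilizers, so $\varphi_s$ matches them with the lines over $\partial V_s$. Choose equivariant orientation-preserving diffeomorphisms between matched lines. In arclength coordinates the choices form a convex set, so they can be made continuously in $s$. Extend them to collars.

3. The lines over $\partial U$ and $\partial U_s$ are matched in the same way. The maps $\tilde f$ and $\tilde p_s$ carry matched lines diffeomorphically to matched lines, because $\varphi_sf_*=p_{s*}\varphi_s$. So the equation
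$$\tilde p_s\tilde h_s=\tilde h_s\tilde f \tag{5}$$
defines $\tilde h_s$ uniquely and equivariantly near the lines over $\partial U$.

4. Extend over $A$ and over $V\setminus\operatorname{int}U$, compatibly with the chosen lifts. For each $s$ an extension exists, by isotoping the map $k$ of Lemma 9. Any two extensions are homotopic rel boundary. By (S1) and (S2), the extensions form a fibration over the parameter space with weakly contractible fibers. Choose a section.

Put $g_s=f$ on $U$, and $g_s=h_s^{-1}p_sh_s$ outside $U$. Then $g_s=f$ near $\mathbb C\setminus\operatorname{int}\Sigma$. The lifts of $g_s$ and $f$ agree over $\partial\Sigma$, so the two maps $\Sigma\to\Omega$ are homotopic rel boundary. All orbits outside $K$ escape. Thus $g_s$ is a family in $\mathcal Z$.

**Identification of the straightening.** Fix $s$. The map $\tilde f$ takes each component over $U\setminus K$ homeomorphically to a component over $V\setminus K$. The same holds for $\tilde p_s$, and these components are matched through their boundary lines. Hence (5) extends $h_s$ inward, one level at a time, to a diffeomorphism $h:X_f\to X_s$. It induces $\varphi_s$ and satisfies $hg_s=p_sh$.

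We claim that $|h(z)-k(z)|\to0$ as $z\to K$. Take the curves $\ell_z$ of Lemma 7 for $f$ and $\varepsilon$. The diameter of $k(\ell_z)$ tends to zero by uniform continuity. The curves $h(\ell_z)$ are iterated $p_s$-lifts of loops of bounded length in a compact subset of $V_s\setminus K_s$. So their diameters also tend to zero, by the Schwarz lemma argument of Lemma 7. The curves $h(\ell_z)$ and $k(\ell_z)$ are homotopic to the same figure eight, so they intersect. This proves the claim.

Consequently $h$ extends by $k|_K$ to a homeomorphism of $\mathbb C$. The homeomorphism $\Phi=h\circ q_{g_s}^{-1}$ conjugates $P_{g_s}$ to $p_s$ on the basin of infinity. Near infinity it is conformal and of the form $z+O(1/z)$. By the conjugacy equation, it is conformal on the whole basin. Lemma 5 gives $P_{g_s}=p_s$ and $q_{g_s}=h$ on $X_f$. Hence $\operatorname{St}(g_s)=(p_s,\varphi_s)$. ∎

## 7. Proofs of the main statements

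*Proof of the Theorem.* By Lemma 4, $H$ contains a central polynomial. Transport along a path identifies the corresponding spaces $\mathcal T$, so we may assume that $f$ is central.

Take any map $S^n\to\mathcal T(f)$ with $n\ge0$. By Lemma 4 and homotopy lifting, it is homotopic to a central family. By Proposition 6, that family is $\operatorname{St}(g_s)$ for some family $g_s$ in $\mathcal Z$. By Proposition 3, $g_s$ extends over $B^{n+1}$. Straightening the extension gives a null-homotopy.

Thus the nonempty manifold $\mathcal T(f)$ is weakly contractible, and hence contractible. In particular it is connected, so it covers only $H$. This proves (3). It is therefore the universal cover of $H$, which proves (1). The group $C(f)$ acts by deck transformations, simply transitively on each fiber. This proves (2). ∎

*Proof of the Corollary.* Bounded components are cells by [M], and unbounded components are aspherical by the Theorem. The fundamental group of a finite-dimensional aspherical manifold is torsion-free.

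Suppose that $\varphi\in C(f)$ is inner. It fixes the loop $\xi$ around infinity, whose centralizer in $\Pi_f$ is $\langle\xi\rangle$. So $\varphi$ is conjugation by some $\xi^n$. Since $f_*\xi=\xi^d$, the relation $\varphi f_*=f_*\varphi$ says that $\xi^{n(d-1)}$ centralizes $f_*\Pi_f$. By Lemma 7, this subgroup contains the class of a figure eight, so it is not contained in $\langle\xi\rangle$. Hence $n=0$, and $C(f)$ injects into $\operatorname{Out}(\Pi_f)$.

For the shift locus, $K_f$ is a Cantor set, and the monodromy into $\operatorname{Out}(\Pi_f)$ factors through the mapping class group of $\mathbb C\setminus K_f$. ∎
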